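# DIVISION FIELDS OF SEMISTABLE ABELIAN VARIETIES OF ARBITRARY DIMENSION

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a semistable elliptic curve $E/\mathbb Q$ and a prime $\ell\ge 7$, Serre [Se1, Prop. 21] found only two possibilities. Either Galois acts on $E[\ell]$ through all of $\mathrm{GL}_2(\mathbb F_\ell)$, or the constituents of $E[\ell]$ are $\mathbb Z/\ell$ and $\boldsymbol\mu_\ell$. The classification of abelian varieties with few bad primes ([Fo1], [Ab1], [BK1], [Cal], [Sch], [BK4]) calls for such information about a variety $A$ whose dimension is not known in advance. The group to be understood is
$$H=\mathrm{Gal}(\mathbb Q(A[\ell])/\mathbb Q(\boldsymbol\mu_\ell)).$$

Class numbers and discriminant bounds apply in every dimension, but only to small $\ell$. Thus Brumer and Kramer [BK2, Prop. 3.5] prove that a nilpotent $H$ is an $\ell$-group when $A$ is semistable and $\ell\le 19$ is a prime of good reduction. The theory of Nori and Serre compares $H$ with an algebraic group, but requires $\ell$ to be large in terms of $\dim A$. We show that, for semistable varieties, the dimension plays no role.

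Write $G'$ for the commutator subgroup of a group $G$ and $O_\ell(G)$ for its largest normal $\ell$-subgroup.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Let $A/\mathbb Q$ be a semistable abelian variety, of any dimension and conductor. Let $\ell>C$ and let $V$ be the semisimplification of $A[\ell]$. Then there is a connected reductive $\mathbb F_\ell$-subgroup $\mathbf G$ of $\mathrm{GL}(V)$ such that*
$$\mathrm{Gal}(\mathbb Q(V)/\mathbb Q)\subseteq \mathbf G(\mathbb F_\ell)\qquad\text{and}\qquad H/O_\ell(H)=\mathbf G(\mathbb F_\ell)'.$$
*In particular, $H/O_\ell(H)$ is a central product, possibly empty, of quasisimple groups of Lie type in characteristic $\ell$.*

So alternating groups, sporadic groups and groups of Lie type in other characteristics never occur as composition factors, however large $A$ may be. In odd dimension we obtain a criterion for surjectivity.

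**Corollary 1.2.** *Let $A/\mathbb Q$ be semistable of odd dimension $g$ and let $\ell>C$. Suppose that $A[\ell]\otimes\overline{\mathbb F}_\ell$ is irreducible and is not a tensor product of two projective representations of dimension greater than $1$. Then $\mathrm{Gal}(\mathbb Q(A[\ell])/\mathbb Q)=\mathrm{GSp}_{2g}(\mathbb F_\ell)$.*

For solvable division fields we find the exact range of primes.

**Theorem 1.3.** *Let $A/\mathbb Q$ be semistable. Assume that $\ell\ge7$, or that $\ell=5$ and $A$ has good reduction at $5$. Then $\mathbb Z/\ell$ and $\boldsymbol\mu_\ell$ are the only possible constituents of $A[\ell]$ with solvable field of points. Consequently:*

(a) *if $H$ is solvable, then it is an $\ell$-group;*

(b) *if $A$ has a point of order $\ell$ over a solvable extension of $\mathbb Q$, then a variety $\mathbb Q$-isogenous to $A$ has a rational point of order $\ell$.*

Tate asked whether $\mathbb Z/\ell$ and $\boldsymbol\mu_\ell$ are the only simple commutative finite flat group schemes over $\mathbb Z$ killed by $\ell$. This is so for $\ell\le17$ by Fontaine and Abrashkin, and for $\ell=19$ by Dembélé and Schoof [DS].

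**Corollary 1.4.** *A simple commutative finite flat group scheme over $\mathbb Z$ whose field of points is solvable is $\mathbb Z/\ell$ or $\boldsymbol\mu_\ell$ for some prime $\ell$.*

The same proofs apply to cohomology of any degree, with bounds independent of the Betti number. Let $\omega$ be the mod $\ell$ cyclotomic character.

**Theorem 1.5.** *Let $X/\mathbb Q$ be smooth and proper, with semistable reduction everywhere and good reduction at $\ell$. Let $w\ge1$ and let $V$ be the semisimplification of $H^w(X_{\overline{\mathbb Q}},\mathbb F_\ell)$.*

(a) *If $\ell>Cw$, there is a connected reductive $\mathbb F_\ell$-subgroup $\mathbf G$ of $\mathrm{GL}(V)$ such that $\mathbf G(\mathbb F_\ell)$ contains the image of $G_{\mathbb Q}$ and $\mathbf G(\mathbb F_\ell)'$ is the image of $G_{\mathbb Q(\boldsymbol\mu_\ell)}$.*

(b) *If $\ell>4w+1$, every constituent of $V$ with solvable image is a power of $\omega$.*

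The paper is arranged as follows. In section 3, we show that the Galois group is generated by elements of small "width". This already settles the solvable case, in section 4. In section 5, each generator is placed in a connected group, and these groups generate $\mathbf G$. The finite group and $\mathbf G$ have the same invariant subspaces in tensor powers of degree up to a constant times $\ell/w$. A count of polynomial functions then shows that conjugacy classes in the finite group are very large. In section 6, we use this to rule out all simple groups except those of Lie type in characteristic $\ell$. That step relies on the classification of finite simple groups, and we have not computed $C$. Section 7 contains the proof of Corollary 1.2 and examples showing that the hypotheses are needed.

With a bound on $\ell$ depending on the dimension, groups like $\mathbf G$ were constructed by Nori [No] and Serre [Se2], and studied further by Wintenberger [Wi] and Hui [Hui]. Ribet [Ri] treated semistable representations of dimension 2 over arbitrary finite fields. When inertia acts by transvections, much is known in every dimension; see [BK3]. Bartels and Malinin [BM] assert a result on Galois stable matrix groups that would answer Tate's question in full. The later literature treats that question as open, and we do not use their result.

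We do not settle Tate's question. For $\ell>C$, Corollary 6.5 reduces it to excluding groups of Lie type in characteristic $\ell$, which appears to require a generalization of Serre's modularity conjecture.

## 2. Acknowledgments

The torus attached to tame inertia is due to Serre [Se2]. The one-parameter group through a unipotent element is used as in Nori [No] and Serre [Se3]. Small minimal polynomials and clustered eigenvalues are classical constraints on finite linear groups, going back to Blichfeldt, to Hall and Higman [HH] and to Thompson's quadratic pairs [Th]. The idea of recognizing a finite group from its invariant subspaces in a few tensor powers comes from Larsen and Pink [LP] and from Guralnick and Tiep [GT].

## 3. Controlling the inertia groups

Put $k=\overline{\mathbb F}_\ell$. Let $V$ be a finite dimensional $\mathbb F_\ell$-vector space and set $\bar V=V\otimes k$. Write $\mathcal I_p$ for an inertia group at $p$ and $\theta_f:\mathcal I_\ell\to\mathbb F_{\ell^f}^\times$ for a fundamental character of level $f$. Fix an integer $w$ with $1\le w\le \ell-2$. We say that a representation of $G_{\mathbb Q}$ on $V$ has *weight at most $w$* if:

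(S1) $(\sigma-1)^{w+1}=0$ on $V$ for all $\sigma\in\mathcal I_p$ and all $p\ne\ell$;

(S2) for some $f$, each character of $\mathcal I_\ell$ occurring in $\bar V$ is $\theta_f^{\,e_0+e_1\ell+\dots+e_{f-1}\ell^{f-1}}$ with $0\le e_i\le w$;

(S3) the image of $\mathcal I_\ell$ has no quotient of order $\ell$.

These properties pass to subquotients and to the semisimplification.

**Lemma 3.1.** *Let $\ell$ be odd.*

(i) *The generic fiber of a commutative finite flat group scheme over $\mathbb Z$ killed by $\ell$ has weight at most $1$.*

(ii) *If $A/\mathbb Q$ is semistable, then $A[\ell]$ has weight at most $1$.*

(iii) *If $X$ is as in Theorem 1.5 and $w\le\ell-2$, then the dual of $H^w(X_{\overline{\mathbb Q}},\mathbb F_\ell)$ has weight at most $w$.*

*Proof.* Let $K$ be the completion of $\mathbb Q_\ell^{\rm nr}$. The ramification break of a cyclic extension of $K$ of degree $\ell$ is a positive integer. Hence (S3) holds whenever all upper breaks are less than 1.

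In case (i), the breaks are at most $1/(\ell-1)$ by [Fo1, Thm. A], and (S2) is [Ra1, Cor. 3.4.4]. In case (iii), the breaks are at most $w/(\ell-1)$ by [Ab2], [Fo2], and (S2) is the tame inertia theorem; see [Car]. Inertia at $p\neq\ell$ acts trivially on the sheaves of nearby cycles [RZ], so their spectral sequence gives (S1).

In case (ii), property (S1) is Grothendieck's criterion [Gro]. Over $K$ we have a uniformization $A=\mathcal G/Y$, where $\mathcal G$ is an extension of an abelian scheme over $\mathcal O_K$ by a split torus and $Y\subset\mathcal G(K)$ is a lattice [Ra2]. Write each $y\in Y$ uniquely as $u(y)\lambda_y(\ell)$, with $u(y)\in\mathcal G(\mathcal O_K)$ and $\lambda_y$ a cocharacter of the torus. The $\ell$-torsion $\mathcal V$ of the 1-motive $u:Y\to\mathcal G$ is finite flat over $\mathcal O_K$. Both $\mathcal V$ and $A[\ell]$ are extensions of $Y/\ell Y$ by $\mathcal G[\ell]$, which gives (S2). They become isomorphic over $K(\ell^{1/\ell})$, where the homomorphism $y\mapsto\lambda_y(\ell)$ is divisible by $\ell$.

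Put $E=K(\mathcal V,\boldsymbol\mu_\ell)$ and $E_1=E(\ell^{1/\ell})$, so that $E_1\supseteq K(A[\ell])$. By Fontaine's bound, $\mathrm{Gal}(E/K)$ has no quotient of order $\ell$. The group $\mathrm{Gal}(E_1/E)$ has order 1 or $\ell$, and conjugation acts on it through $\omega\ne1$. It therefore dies in every abelian quotient of $\mathrm{Gal}(E_1/K)$, and (S3) follows. □

We say that $g\in\mathrm{GL}(V)$ has *width at most $w$* in either of the following cases:

(W1) $(g-1)^{w+1}=0$;

(W2) $g$ is semisimple and, for some $f$ and some generator $\zeta$ of $\mathbb F_{\ell^f}^\times$, each eigenvalue of $g$ is $\zeta^{e_0+e_1\ell+\dots+e_{f-1}\ell^{f-1}}$ with $0\le e_i\le w$.

**Lemma 3.2.** *If $V$ has weight at most $w$, then the image of $G_{\mathbb Q}$ is generated by elements of width at most $w$.*

*Proof.* By Minkowski's theorem, the image is generated by inertia groups. Those at $p\ne\ell$ consist of elements satisfying (W1).

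Let $I$ be the image of $\mathcal I_\ell$. Choose $\tau\in\mathcal I_\ell$ lifting a topological generator of tame inertia, and let $t\in I$ be the semisimple part of its image. Then $t$ satisfies (W2), with $\zeta=\theta_f(\tau)$. The quotient of $I$ by the normal closure of $t$ is an $\ell$-group, so it is trivial by (S3). Hence the conjugates of $t$ generate $I$. □

## 4. Solvable division fields

**Lemma 4.1.** *Let $\ell>4w+1$ and let $g$ have width at most $w$. Let $U$ be a $g$-stable subquotient of $\bar V$, and let $W$ be $U$ or $\mathrm{End}\,U$. If $g$ permutes a family of independent non-zero subspaces of $W$, then it stabilizes each of them.*

*Proof.* Suppose that $W_1,\dots,W_n$ form a cycle of length $n>1$.

In case (W1), we have $g^\ell=1$, so $n=\ell$. Then $(g-1)^{\ell-1}=1+g+\dots+g^{\ell-1}$ is non-zero on $W_1$. But $(g-1)^{2w+1}=0$ on $W$, and $2w+1\le\ell-1$.

In case (W2), the integer $n$ is prime to $\ell$, and the set of eigenvalues of $g$ on $\bigoplus W_i$ is stable under multiplication by the $n^{\rm th}$ roots of unity. Send $\zeta^a$ to $a/(\ell^f-1)\in\mathbb R/\mathbb Z$. The eigenvalues on $U$ lie in $[0,w/(\ell-1)]$. Those on $W$ therefore lie in an arc of length $2w/(\ell-1)<1/2$. Such an arc contains no coset of $\frac1n\mathbb Z/\mathbb Z$. □

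**Proposition 4.2.** *Let $\ell>4w+1$ and let $G\subseteq\mathrm{GL}(V)$ be generated by elements of width at most $w$. Then every solvable normal subgroup of $G$ acts by scalars on every irreducible constituent $U$ of $\bar V$.*

*Proof.* Replace $G$ by its image in $\mathrm{GL}(U)$ and let $Z$ be its subgroup of scalars. An abelian normal subgroup acts semisimply by Clifford's theorem, and $G$ permutes its weight spaces. By Lemma 4.1, each weight space is stable under the generators of $G$. So there is only one, and every abelian normal subgroup lies in $Z$.

If the claim fails, there is a normal subgroup $R\supsetneq Z$ with $R/Z$ abelian. The center of $R$ is $Z$, by the previous paragraph. Each $x\in R$ is an eigenvector for the conjugation action of $R$ on $\mathrm{End}\,U$, and distinct cosets $xZ$ give distinct characters. Hence the lines $kx$, for $x\in R/Z$, are independent. They are permuted by $G$, so each is stable by Lemma 4.1. Then $\langle x,Z\rangle$ is an abelian normal subgroup for every $x\in R$. This forces $R=Z$, a contradiction. □

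**Corollary 4.3.** *Let $\ell>4w+1$. An irreducible representation $V$ of weight at most $w$ with solvable image is $\omega^j$ for some $0\le j\le w$.*

*Proof.* By Lemma 3.2 and Proposition 4.2, the constituents of $\bar V$ are characters. They have order prime to $\ell$ and are unramified outside $\ell$ by (S1). Hence they are powers of $\omega$, and (S2) bounds the exponent. □

This proves Theorem 1.5(b), in view of Lemma 3.1.

**Proof of Theorem 1.3.** For $\ell\ge7$, the first assertion is Corollary 4.3 with $w=1$.

Let $\ell=5$ and let $V$ be a constituent with solvable image $G$. Since $O_5(G)=1$, the minimal polynomial of an element of order 5 has degree at least 4, by [HH, Thm. B]. So (S1) shows that $V$ is unramified outside 5. Since $A$ has good reduction at 5, the module $V$ prolongs to a finite flat group scheme over $\mathbb Z$. It is $\mathbb Z/5$ or $\boldsymbol\mu_5$ by [Fo1, Thm. B].

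In (a), the group $H$ now acts trivially on every constituent, so it is an $\ell$-group. In (b), the Galois module generated by the given point has solvable image, so it contains $\mathbb Z/\ell$ or $\boldsymbol\mu_\ell$. In the second case, the dual of $A/\boldsymbol\mu_\ell$ contains $\mathbb Z/\ell$. □

**Proof of Corollary 1.4.** A simple group scheme is killed by a prime $\ell$ and has irreducible generic fiber. For $\ell\le5$, the result is contained in [Fo1], [Ab1]. For $\ell\ge7$, the group scheme has order $\ell$ by Corollary 4.3, and we conclude by [TO]. □

## 5. The algebraic envelope

Fix an integer $m\ge2$. In this section, $G$ is any subgroup of $\mathrm{GL}(V)$ satisfying the following.

**Basic Assumptions.**

(C1) $V$ is a semisimple $G$-module;

(C2) $G$ is generated by a given set of elements of width at most $w$;

(C3) $\ell\ge2mw+2$.

We attach to each generator a connected group that contains it. For a generator $u$ satisfying (W1), take the image of the homomorphism
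$$\mathbb G_a\to\mathrm{GL}(\bar V),\qquad s\mapsto u^s=\sum_{j=0}^w\binom sj(u-1)^j.$$
For a generator $t$ satisfying (W2), each eigenvalue determines its digits $(e_i)$, because $w\le \ell-2$. Let $(z_i)\in\mathbb G_m^f$ act on the corresponding eigenspace by $\prod z_i^{e_i}$. The image of $\mathbb G_m^f$ is a torus, and $(\zeta,\zeta^\ell,\dots,\zeta^{\ell^{f-1}})$ maps to $t$. Frobenius permutes the eigenspaces by shifting the digits cyclically, so this torus is defined over $\mathbb F_\ell$.

The *envelope* $\mathbf G$ is the group generated by all of these subgroups. It is closed, connected and defined over $\mathbb F_\ell$, and $G\subseteq\mathbf G(\mathbb F_\ell)$.

Let $\mathcal T_j$ be the class of $\mathbf G$-modules that are subquotients of finite direct sums of modules $\bar V^{\otimes a}\otimes(\bar V^*)^{\otimes b}$ with $0\le a,b\le j$. This class is closed under duals and direct sums, and $\mathcal T_i\otimes\mathcal T_j\subseteq\mathcal T_{i+j}$.

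**Lemma 5.1.** *If $W\in\mathcal T_m$, then every $G$-stable subspace $W_0$ of $W$ is $\mathbf G$-stable.*

*Proof.* By taking inverse images, we may assume that $W$ is a direct sum of tensor spaces as above.

The matrix entries of $u^s$ on $W$ are polynomials in $s$ of degree at most $2mw<\ell$. For $x\in W_0$, the image of $u^sx$ in $W/W_0$ vanishes for all $s\in\mathbb F_\ell$. It therefore vanishes identically.

The weights of the torus $\mathbb G_m^f$ attached to $t$ lie in $[-mw,mw]^f$. Suppose that two of them give the same eigenvalue of $t$, and let $(d_i)$ be their difference. Then $|d_i|\le\ell-2$ and $\sum d_i\ell^i\equiv0\bmod(\ell^f-1)$. This sum has absolute value less than $\ell^f-1$, so it is zero. Reducing modulo $\ell$ repeatedly gives $d_i=0$ for all $i$. Thus the eigenspaces of $t$ are the weight spaces of the torus, and every $t$-stable subspace is stable under the torus. □

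In particular, $\bar V$ is a faithful semisimple $\mathbf G$-module, so $\mathbf G$ is reductive.

Let $\mathbf H$ be a simple factor of the adjoint group of $\mathbf G$ over $k$. Let $\rho$ be its rank and let $\Gamma$ be the image of $G$ in $\mathbf H$. Write $\mathfrak l$ for the irreducible $\mathbf H$-module whose highest weight is the highest root. It is a composition factor of $\mathrm{Lie}\,\mathbf G\subseteq\mathrm{End}\,\bar V$, so $\mathfrak l\in\mathcal T_1$. Since $\ell\ge5$, we have $\mathfrak l=\mathrm{Lie}\,\mathbf H$, except in type $A_{n-1}$ with $\ell\mid n$, where $\mathfrak l$ is an ideal of codimension 1. In all cases $\mathfrak l$ is a simple Lie algebra on which $\mathrm{Aut}\,\mathbf H$ acts faithfully.

We also note that a proper closed subgroup $\mathbf B$ of $\mathbf H$ satisfies
$$(5.2)\qquad\qquad \dim\mathbf H/\mathbf B\ge\rho.$$
Indeed, a maximal torus acts faithfully on $\mathbf H/\mathbf B$, and so has an orbit of dimension $\rho$.

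**Lemma 5.3.** *With this notation, the following hold.*

(i) *If $\rho\ge2$, then $\Gamma$ normalizes no proper closed subgroup of $\mathbf H$ of dimension at least $2$.*

(ii) *If $\mathfrak l_1$ and $\mathfrak l_2$ belong to distinct simple factors over $k$, then $\mathrm{Hom}(\mathfrak l_1,\mathfrak l_2)$ has no $G$-stable line.*

(iii) *If $2j\le m$, then every $y\ne1$ in $\mathbf H(k)$ has at least $\binom{\rho+j}{j}$ conjugates under $\Gamma$.*

*Proof.* By Lemma 5.1, the group $\Gamma$ is irreducible on $\mathfrak l$. The Lie algebra of a subgroup as in (i) is $\Gamma$-stable and meets $\mathfrak l$, so it contains $\mathfrak l$. The subgroup then has codimension at most 1, contrary to (5.2).

The module in (ii) lies in $\mathcal T_2$ and is irreducible for $\mathbf G$. Hence it is irreducible for $G$.

For (iii), regard $\mathbf H(k)$ as a subset of $\mathrm{End}\,\mathfrak l$ and let $\mathcal O$ be the conjugacy class of $y$ in $\mathbf H$. By (5.2), we have $\dim\mathcal O\ge\rho$. Consider the equivariant map
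$$\nu:\mathcal O\to(k\oplus\mathrm{End}\,\mathfrak l)^{\otimes j},\qquad x\mapsto(1,x)^{\otimes j},$$
whose target lies in $\mathcal T_{2j}$. The span of the image of the $\Gamma$-orbit of $y$ is $G$-stable. By Lemma 5.1, it equals the span of $\nu(\mathcal O)$.

The dual of this last space consists of the restrictions to $\mathcal O$ of the polynomials of degree at most $j$ on $\mathrm{End}\,\mathfrak l$. Some $\rho$ of the coordinates are algebraically independent on $\mathcal O$. The span therefore has dimension at least $\binom{\rho+j}{j}$, and the orbit has at least that many elements. □

## 6. Conjugacy classes and the proof of Theorem 1.1

We use three results on linear groups, in the following forms. Assume $\ell\ge5$.

**(A)** ([LP, Thm. 0.5].) For each irreducible root system, the split adjoint group $\mathbf H$ over $\mathbb Z$ has a representation $R$ on a finite free module with this property. If $\Gamma\subset\mathbf H(k)$ is finite and every $\Gamma$-stable subspace of $R\otimes k$ is $\mathbf H$-stable, then $\mathbf H_k$ has a form over a finite field $\mathbb F_q$ for which
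$$(6.1)\qquad\qquad \mathbf H(\mathbb F_q)'\subseteq\Gamma\subseteq\mathbf H(\mathbb F_q).$$

**(B)** (Aschbacher's theorem, in the form [LiS, Thm. 1].) Let $\mathbf H$ be the adjoint group of $\mathrm{SL}(M)$, $\mathrm{Sp}(M)$ or $\mathrm{SO}(M)$, where $n=\dim_kM\ge10$. A finite subgroup $\Gamma$ of $\mathbf H$ satisfies one of the following:

- it lies in a proper closed subgroup of dimension at least 2;
- $M$ is orthogonal and $\Gamma$ permutes the lines of an orthogonal basis;
- it normalizes an elementary abelian subgroup of $\mathbf H$ of order $n^2$;
- it is almost simple, and its socle is irreducible on $M$.

**(C)** (Steinberg [St].) Let $S$ be a simple group of Lie type over $\mathbb F_q$, with $q=\ell^e$. Its universal central extension is $\mathbf L(\mathbb F_q)$, with $\mathbf L$ simply connected and absolutely almost simple. Put $\mathbf R=\mathrm{Res}_{\mathbb F_q/\mathbb F_\ell}\mathbf L$, so that $\mathbf R_k$ is a product of $e$ factors. Isomorphisms between such groups $S$ come from isomorphisms between the groups $\mathbf R$. Restriction gives a bijection from the irreducible $\mathbf R_k$-modules with $\ell$-restricted highest weight to the irreducible $k[\mathbf L(\mathbb F_q)]$-modules.

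**Lemma 6.2.** *There is an absolute integer $c\ge2$ with the following property. Let $S\subset\mathrm{PGL}_n(k)$ be a non-abelian finite simple group, not of Lie type in characteristic $\ell$. Then some $y\ne1$ in $S$ has at most $n^c$ conjugates under $\mathrm{Aut}\,S$.*

*Proof.* Since $n\ge2$, we may disregard finitely many groups $S$. If $S$ is alternating of degree $d\ge9$, then $n\ge d-2$ by [KL, Prop. 5.3.7], and we take a 3-cycle.

By the classification, it remains to treat groups of Lie type over a field $\mathbb F_r$ with $r$ prime to $\ell$. Let $a$ be the rank of the underlying algebraic group. The bounds of Landazuri and Seitz [LaS] give $n\ge r^{\epsilon a}$ for an absolute $\epsilon>0$.

If $a\le8$, then $|S|\le r^{248}$ and any $y\neq1$ will do. If $a>8$, then $S$ is classical, and its natural module has dimension at most $2a+1$ over a field with at most $r^2$ elements. Its long root elements form a set stable under $\mathrm{Aut}\,S$. They are represented by matrices $x$ with $\mathrm{rank}(x-1)\le2$, so they number at most $r^{8(2a+1)}\le n^{24/\epsilon}$. □

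We now choose the constants. First fix $n_0\ge10$ such that
$$\frac{((n-1)/2)^{c+1}}{(c+1)!}>n^c\qquad\text{for all } n\ge n_0 .$$
Call an irreducible root system *small* if it is exceptional, or classical with natural module of dimension less than $n_0$. There are finitely many small systems.

For each of them, the representation $R\otimes\mathbb Q$ of (A) is a direct summand of a finite sum of tensor powers of the adjoint representation, since the latter is faithful and self-dual. Choose $m\ge2(c+1)$ to bound all the tensor degrees that occur. Choose $\ell_0\ge n_0$ so that these decompositions persist in characteristic $\ell>\ell_0$. Finally, put $C=\max(2m+2,\ell_0)$.

Assume (C1), (C2) and $\ell>Cw$. Then (C3) holds, so section 5 applies.

**Proposition 6.3.** *Each simple factor $\mathbf H$ has a form over a finite field $\mathbb F_q$ for which (6.1) holds.*

*Proof.* If the root system is small, then $R\otimes k\in\mathcal T_m$, and we conclude by Lemma 5.1 and (A).

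Otherwise $\mathbf H$ is classical, with natural module $M$ of dimension $n\ge n_0$ and rank $\rho\ge(n-1)/2$. By Lemma 5.3(iii) with $j=c+1$, every $y\ne1$ in $\mathbf H(k)$ has more than $n^c$ conjugates under $\Gamma$.

We examine the cases in (B). The first is excluded by Lemma 5.3(i). In the second, the element $\mathrm{diag}(-1,-1,1,\dots,1)$ has fewer than $n^2$ conjugates. In the third, so does every element of the normalized subgroup. Hence $\Gamma$ is almost simple, with socle $S$ irreducible on $M$. By Lemma 6.2, the group $S$ is of Lie type in characteristic $\ell$.

Use the notation of (C). The projective action of $S$ lifts to $\mathbf L(\mathbb F_q)$, and then extends to make $M$ a restricted irreducible $\mathbf R_k$-module. Let $\mathbf B$ be the image of $\mathbf R_k$ in $\mathrm{PGL}(M)$. We claim that $\mathbf B$ lies in $\mathbf H$ and is normalized by $\Gamma$.

If $\mathbf H$ is symplectic or orthogonal, the perfect group $\mathbf L(\mathbb F_q)$ preserves the bilinear form. Then $M\simeq M^*$ as $\mathbf R_k$-modules, by (C). By Schur's lemma for $\mathbf L(\mathbb F_q)$, such an isomorphism is a multiple of the given form. Thus $\mathbf B\subseteq\mathbf H$ in all cases.

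Next, conjugation by $\gamma\in\Gamma$ on $S$ comes from an automorphism $\alpha$ of $\mathbf R$. The twist of $M$ by $\alpha$ is again restricted, and is isomorphic to $M$ over $\mathbf L(\mathbb F_q)$. So the two are isomorphic over $\mathbf R_k$. By Schur's lemma, the isomorphism is given by $\gamma$, up to a scalar. This proves the claim.

Lemma 5.3(i) now gives $\mathbf B=\mathbf H$. Since $\mathbf H$ is simple, exactly one factor of $\mathbf R_k$ acts non-trivially. It maps onto $\mathbf H$ by an isogeny, which is central because $M$ is restricted and $\ell\ge5$. This gives $\mathbf H$ an $\mathbb F_q$-form with $S=\mathbf H(\mathbb F_q)'$. Let $F$ be its Frobenius endomorphism. For $\gamma\in\Gamma$, the element $\gamma^{-1}F(\gamma)$ centralizes $S$, so it is trivial. Hence $\Gamma\subseteq\mathbf H(\mathbb F_q)$. □

**Theorem 6.4.** *Let $\ell>Cw$. Suppose that $G\subseteq\mathrm{GL}(V)$ acts semisimply and is generated by elements of width at most $w$. Then its envelope $\mathbf G$ is connected and reductive, $G\subseteq\mathbf G(\mathbb F_\ell)$, and $G'=\mathbf G(\mathbb F_\ell)'$.*

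*Proof.* Only the last equality remains. Write the adjoint group of $\mathbf G$ as a product of $\mathbb F_\ell$-simple groups $\mathrm{Res}_{\mathbb F_{\ell^d}/\mathbb F_\ell}\mathbf H$. Each has $d$ simple factors over $k$. The $G$-modules attached to these factors are the Frobenius twists $\mathfrak l^{(i)}$, for $i$ modulo $d$.

We first show that the form of $\mathbf H$ in Proposition 6.3 is the given one over $\mathbb F_{\ell^d}$. Write $q=\ell^e$ and $S=\Gamma'=\mathbf H(\mathbb F_q)'$. By (C), the $S$-module $\mathfrak l$ is irreducible, and is isomorphic to $\mathfrak l^{(i)}$ only when $e\mid i$. Thus $e\mid d$. On the other hand, $\mathfrak l^{(e)}\simeq\mathfrak l$ as $G$-modules, since $\Gamma\subseteq\mathbf H(\mathbb F_q)$. So $d\mid e$ by Lemma 5.3(ii).

The two forms are therefore defined over the same field, and their Frobenius endomorphisms differ by an automorphism of $\mathbf H$. This automorphism fixes $S$ pointwise, so it acts on $\mathfrak l$ by a scalar. It preserves the bracket, so it is trivial. Hence $G'$ maps onto the simple group $\mathbf H(\mathbb F_{\ell^d})'$.

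Now let $S_1$ and $S_2$ be the simple groups belonging to two distinct $\mathbb F_\ell$-simple factors. If $G'$ does not map onto $S_1\times S_2$, its image is the graph of an isomorphism. By (C), we then have $\mathfrak l_1^{(i)}\simeq\mathfrak l_2$ as $G'$-modules for some $i$. But then $\mathrm{Hom}_{G'}(\mathfrak l_1^{(i)},\mathfrak l_2)$ is a $G$-stable line, contrary to Lemma 5.3(ii). A subgroup of a product of non-abelian simple groups that maps onto each pair of factors is the whole product. Hence $G'$ maps onto $\prod S_i$.

Let $G^+$ be the image in $\mathbf G(\mathbb F_\ell)$ of the $\mathbb F_\ell$-points of the simply connected cover of the derived group. For $\ell\ge5$, this group is perfect and equals $\mathbf G(\mathbb F_\ell)'$. Its image in the adjoint group is $\prod S_i$, so $G^+\subseteq G\cdot Z(\mathbf G)(k)$. Taking commutators, we find $G^+\subseteq G'\subseteq G^+$. □

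**Corollary 6.5.** *Let $V$ be a semisimple representation of $G_{\mathbb Q}$ of weight at most $w$, with $\ell>Cw$. Then its image $G$ lies in $\mathbf G(\mathbb F_\ell)$ for a connected reductive group $\mathbf G$ such that the image of $G_{\mathbb Q(\boldsymbol\mu_\ell)}$ is $\mathbf G(\mathbb F_\ell)'$.*

*Proof.* Apply Lemma 3.2 and Theorem 6.4. The group $G'=G^+$ contains every unipotent element of $\mathbf G(\mathbb F_\ell)$. So the abelian extension of $\mathbb Q$ with group $G/G'$ is unramified at all primes $p\neq\ell$ and tame at $\ell$. By the Kronecker-Weber theorem, it lies in $\mathbb Q(\boldsymbol\mu_\ell)$. Thus the image of $G_{\mathbb Q(\boldsymbol\mu_\ell)}$ is contained in $G'$. The opposite inclusion holds because $\mathbb Q(\boldsymbol\mu_\ell)/\mathbb Q$ is abelian. □

**Proof of Theorems 1.1 and 1.5(a).** Both follow from Lemma 3.1 and Corollary 6.5, applied in the second case to the dual of $V$. For Theorem 1.1, note that $O_\ell(H)$ is the kernel of the action of $H$ on the semisimplification of $A[\ell]$. The group $G^+$ is a central quotient of a product of quasisimple groups $\mathbf L(\mathbb F_q)$. □

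**Remark.** Over a number field in which $\ell$ is unramified, Theorem 6.4 applies in the same way to the normal subgroup generated by the inertia groups. The remaining quotient belongs to an extension unramified at all finite places.

## 7. Large and small $\ell$-division fields

**Proof of Corollary 1.2.** Put $V=A[\ell]$. A polarization not divisible by $\ell$ has degree prime to $\ell$, because $V$ is irreducible. Hence the image $G$ lies in $\mathrm{GSp}_{2g}(\mathbb F_\ell)$, with multiplier $\omega$. Lemma 5.1, applied to the line spanned by the pairing, gives $\mathbf G\subseteq\mathrm{GSp}_{2g}$. The irreducible module $\bar V$ is a tensor product of modules for the simple factors of $\mathbf G$. By hypothesis, there is only one such factor.

The element $t$ of Lemma 3.2 is not a scalar. Otherwise it would be $1$ or $\omega(\tau)$, and neither scalar has multiplier $\omega(\tau)$. So one coordinate of the torus attached to $t$ is a cocharacter $\mu$ of $\mathbf G$ whose weights on $\bar V$ are exactly 0 and 1.

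The representation in characteristic zero with the same highest weight has the same extreme weights, so its $\mu$-weights are also 0 and 1. By the classification of such pairs [Pi, §4], the root system is classical and the highest weight is minuscule. For a minuscule weight, the dimension and the type of the invariant form are the same in characteristic zero and in odd characteristic. The symplectic possibilities are:

- the standard representation of $\mathrm{Sp}_{2g}$;
- a spin or half-spin representation, whose dimension is a power of 2;
- the representation $\bigwedge^a$ of $\mathrm{SL}_{2a}$, with $a$ odd.

The number $\binom{2a}{a}$ is divisible by 4 unless $a$ is a power of 2. Since $2g\equiv2\bmod4$, the last two cases occur only in dimension 2. Hence the derived group of $\mathbf G$ is $\mathrm{Sp}_{2g}$. By Theorem 6.4, the group $G$ contains $\mathrm{Sp}_{2g}(\mathbb F_\ell)$, and its multiplier is surjective. □

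We end with examples that limit possible improvements.

Theorem 1.3 fails for $\ell=2$ and $3$. The curve $X_0(11)$ has Galois image $\mathrm{GL}_2(\mathbb F_\ell)$ at both primes [Se1], and these groups are solvable. At $\ell=5$, the group $H$ can be a non-trivial $\ell$-group, as it is for $J_0(31)$; see [BK2, §6].

Semistability is needed in Theorems 1.1 and 1.3. For an elliptic curve with complex multiplication and all large $\ell$, the group $H$ is non-trivial, solvable and of order prime to $\ell$.

The bound in Corollary 6.5 must grow linearly with $w$. Let $\ell\equiv3\bmod4$ with $\ell>163$, and induce to $\mathbb Q$ a non-trivial character of the class group of $\mathbb Q(\sqrt{-\ell})$. The result, viewed over $\mathbb F_\ell$, has weight at most $(\ell-1)/2$ and non-abelian dihedral image.

Finally, the cusp form of level 1 and weight 16 has projective image $\mathcal S_4$ modulo 59 ([SD], [Ha]). Here $w=15$ and $\ell=4w-1$, just below the range of Corollary 4.3.
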